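\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\uin}{u^{\mathrm{in}}}
\newcommand{\oin}{\omega^{\mathrm{in}}}
\newcommand{\ufin}{u^{\mathrm{fin}}}
\newcommand{\Id}{\mathrm{Id}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Global weak solutions with integrable vorticity for the three-dimensional Euler equations with arbitrary vortex sheet data}
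\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\uin\in L^2(\T^3)$ be a divergence-free field whose vorticity is a finite measure, or lies in $L^p$ for some $1\le p\le 6/5$. We prove that the Euler equations have infinitely many global weak solutions starting from $\uin$ whose vorticity stays in the same class. For positive times, and up to $t=0$ if $\uin$ is smooth, the vorticity can be made continuous in time with values in $L^{\bar p}$, for any given $\bar p<3/2$. The same holds for the Navier--Stokes equations, where the exponent $3/2$ is sharp.
\end{abstract}

\section{Introduction}

We consider the initial value problem
\begin{equation}\label{e:main}
\left\{\begin{aligned}
\del_t u+\div(u\otimes u)+\nabla\pi&=\nu\Delta u,\\
\div u&=0,\\
u|_{t=0}&=\uin
\end{aligned}\right.
\end{equation}
on $\T^3=(\R/2\pi\mathbb Z)^3$, with velocity $u$, pressure $\pi$ and vorticity $\omega=\curl u$. Our main interest is the Euler case $\nu=0$, but every $\nu\ge0$ is allowed. A field $\uin\in L^2$ is called a \emph{vortex sheet datum} if $\oin=\curl\uin$ is a finite measure. We ask whether such a datum has a global solution whose vorticity keeps finite mass. In two dimensions there is the following classical answer.

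\begin{thm}[Planar flows]
Consider the Euler equations on $\R^2$, with compactly supported initial vorticity $\oin$ and locally finite energy.
\begin{enumerate}
\item \textup{\cite{DM}} If $\oin\in L^p$ with $p>1$, there is a global weak solution with $\omega\in L^\infty_tL^p_x$.
\item \textup{\cite{De}} If $\oin$ is a non-negative measure, there is a global weak solution whose vorticity is a measure of bounded mass.
\end{enumerate}
\end{thm}

The sign condition was removed very recently by convex integration \cite{Li,VS}. In three dimensions, vortex stretching destroys the a priori bounds behind Theorem 1.1. To our knowledge, no existence theorem of this kind has been available for general vortex sheet data or $L^p$ vorticities.

Without control of the vorticity, much more is known. Every $L^2$ datum has global weak solutions \cite{Wi}, and even admissible ones \cite{Adm}. Khor, Miao and Ye \cite{KMY} obtained $C^\beta$ solutions from every $C^{\bar\beta}$ datum when $\beta<\bar\beta<1/3$. Dissipative solutions starting from flat sheets, and from regular planar sheets, were constructed in \cite{Sz,MS}. None of these results bounds the mass of the vorticity.

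A second line of work concerns how integrable the vorticity of a flexible solution can be. Buckmaster and Vicol \cite{BV} reached $\omega\in C_tL^1$ in three dimensions, and exponents slightly above $1$ appear in \cite{BCV}. Bru\`e, Colombo and Kumar \cite{BCK} passed the exponent $1$ in two dimensions by using moving dipoles. Nguyen and Wang \cite{NW} carried that method to the three-dimensional Navier--Stokes equations with Hill's vortex. They reach an exponent slightly larger than $6/5$, for a dense set of data.

Our main result applies to every datum.

\begin{thm}\label{t:main}
Let $\nu\ge0$ and $\eta>0$, and let $\uin\in L^2(\T^3)$ be divergence-free. Then \eqref{e:main} has infinitely many weak solutions $u\in C([0,\infty);L^2)$ with the following properties.
\begin{enumerate}
\item If $\oin$ is a finite measure, then $\sup_{t>0}\|\omega(t)\|_{L^1}\le\|\oin\|_{\mathcal M}+\eta$.
\item If $\oin\in L^p$ for some $1\le p\le6/5$, then $\omega\in C([0,\infty);L^p)$.
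\end{enumerate}
\end{thm}

No symmetry, smallness or regularity of the sheet is assumed. The next theorem says that the sheet can be made to dissolve at once into a much more integrable vorticity, and that a later state can be prescribed.

\begin{thm}\label{t:quant}
Let $\nu,\eta,\uin$ be as above, and let $6/5<\bar p<3/2$ and $T>0$. Let $\ufin$ be smooth and divergence-free, with the same mean as $\uin$. Then \eqref{e:main} has a weak solution
\[
u\in C([0,\infty);L^2)\cap C((0,\infty);W^{1,\bar p}),\qquad u(T)=\ufin,
\]
which has property 2 of Theorem \ref{t:main} and satisfies
\[
\sup_{t>0}\|\omega(t)\|_{L^1}\le\max\{\|\oin\|_{\mathcal M},\|\curl \ufin\|_{L^1}\}+\eta .
\]
If $\uin$ is smooth, one can take $u\in C([0,\infty);W^{1,\bar p})$.
\end{thm}

In particular, uniqueness fails in $C_tW^{1,\bar p}$ for every smooth datum and every $\bar p<3/2$. For $\nu>0$ this range is optimal, since $W^{1,3/2}\subset L^3$ and weak solutions are unique in $C_tL^3$ \cite{FLT,LM}.

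We do not claim an energy inequality. For $\nu>0$ our solutions are therefore of a different kind from the non-unique Leray--Hopf solutions of \cite{HWY,HQSZ}, which start from particular singular data. We also leave two questions open. One is whether property 2 holds for all data when $6/5<p<3/2$. The other is the optimal exponent in Theorem \ref{t:quant} when $\nu=0$.

The proof uses several known devices. Cancelling a stress on time average with a travelling vortex of variable size, an auxiliary profile and a time corrector is due to \cite{BCK}; see also \cite{NW}, and \cite{CL} for concentration in time. As in \cite{KMY}, the datum enters through mollifications that are removed in the limit. We arrange this on time intervals accumulating at $0$, as in \cite{VS}. The main new ingredient is Lemma \ref{l:beams}. It uses the pressure to reduce a smooth stress, up to a second order error, to beams whose ends lie on a two-dimensional set. Together with an iteration that counts localised pieces of the stress, this gives the exponent $3/2$.

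Section \ref{s:notation} sets up notation. Section \ref{s:outline} states the iterative proposition and deduces both theorems from it. The perturbation is built in Section \ref{s:step}. The resulting error is estimated in Section \ref{s:est} and decomposed in Section \ref{s:cut}. The appendices treat the vortex ring and the inverse divergence operators.

\section{Notation}\label{s:notation}

Balls $B(x,\rho)$ and time intervals are closed, and small balls of $\T^3$ are identified with Euclidean balls. We write $\PP$ for the Leray projection and $\|\cdot\|_{\mathcal M}$ for the total variation norm. We put $Du=\nabla u+\nabla u^{\mathsf T}$, so that $\div Du=\Delta u$ if $\div u=0$. A \emph{stress} is a field of symmetric $3\times3$ matrices. The \emph{torque} of a compactly supported vector field $f$ is $\int y\times f\dd y$. The inverse divergence operators $\mathcal R$ and $\mathcal S_\rho$ are described in Appendix \ref{s:div}.

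Fix a smooth $\zeta\ge0$ with compact support in $(0,1)$ and integral $1$. For $J=[t',t'+\tau']$ put $\zeta_J(t)=\zeta((t-t')/\tau')/\tau'$.

The notation $X\lesssim Y$ allows a constant depending on the parameter $\eps$ below, and on parameters chosen in terms of $\eps$ alone. It never depends on the index $q$ of the iteration. Constants in derivative bounds may depend on the order, and only boundedly many orders are used.

\begin{defn}
A \emph{weak solution} on an interval $J$ is a divergence-free $u\in C(J;L^2)$ satisfying $\del_tu+\PP\div(u\otimes u)=\nu\Delta u$ in distributions in the interior of $J$.
\end{defn}

Weak solutions on adjacent intervals that agree at the common endpoint form a weak solution on the union.

\section{Outline of the scheme}\label{s:outline}

\subsection{Parameters}

Given $\bar p\in(6/5,3/2)$, fix $\eps\in(0,1/20)$ so small that
\begin{equation}\label{e:eps}
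\frac12+(1+4\eps)\Big(\frac3{\bar p}-\frac52\Big)>\eps .
\end{equation}
Put $s=\eps^2/2$, $\gamma=\eps-3s$ and $N=\lceil 4/s\rceil$. Direct computation gives
\begin{equation}\label{e:par}
(1+3\eps)(1+\gamma)>1+4\eps,\qquad 6\eps(\eps-s)>2s(1+6\eps).
\end{equation}
For integers $q\ge1$ define
\[
\delta_q=2^{-q},\quad r_q=\delta_q^{1+4\eps},\quad d_q=\delta_q^{1+3\eps+s},\quad V_q=\delta_q^{-1-6\eps},\quad I_q=\frac{\delta_q}{V_q},\quad\theta_q=\frac{r_q}{V_q}.
\]
These will be the energy, radius, separation, speed, impulse and time scale of the vortex rings added at step $q$. With $\alpha=(1+6\eps)/(1+4\eps)\in(1,2)$, we have
\begin{equation}\label{e:id}
V_q=r_q^{-\alpha},\qquad I_q=V_qr_q^3=\delta_q^{1/2}r_q^{3/2},\qquad r_q/d_q=\delta_q^{\eps-s}.
\end{equation}

\subsection{A Reynolds flow attaining the initial data}

A \emph{Reynolds flow} is a pair $(u,R)$, where $R$ is a stress, such that
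\begin{equation}\label{e:rey}
\del_tu+\PP\div(u\otimes u+R)=\nu\Delta u,\qquad\div u=0.
\end{equation}
Every smooth divergence-free $u$ with constant mean is a Reynolds flow, with
\begin{equation}\label{e:anypath}
R=-\mathcal R\del_tu-u\otimes u+\nu Du.
\end{equation}
Near $t=0$ we need one whose stress is small.

\begin{lem}\label{l:data}
Let $\uin\in L^2$ be divergence-free. Put $F=\uin\otimes\uin$ and
\[
u^{\mathrm{lin}}(t)=e^{(\nu t+t^2)\Delta}\uin,\qquad u^{\mathrm c}(t)=-t\,\PP\div e^{\sqrt t\Delta}F,\qquad \bar u=u^{\mathrm{lin}}+u^{\mathrm c}.
\]
There is a stress $\bar R$ such that $(\bar u,\bar R)$ is a smooth Reynolds flow for $t>0$, and $\|u^{\mathrm c}(t)\|_{H^1}+\|\bar R(t)\|_{L^1}\to0$ as $t\to0$.
\end{lem}

\begin{proof}
Differentiating in time, we see that \eqref{e:rey} holds with
\[
\bar R=\big(e^{\sqrt t\Delta}F-\bar u\otimes\bar u\big)+\tfrac12\sqrt t\,\Delta e^{\sqrt t\Delta}F-2tDu^{\mathrm{lin}}+\nu Du^{\mathrm c}.
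\]
For $\sigma\le1$ we have $\|e^{\sigma\Delta}\|_{L^1\to H^2}\le C\sigma^{-7/4}$. Hence $\|u^{\mathrm c}\|_{H^1}\le Ct^{1/8}\|F\|_{L^1}$ for $t\le1$, and $\bar u\to\uin$ in $L^2$. So the first and last terms tend to $0$ in $L^1$. The operators $\sigma\Delta e^{\sigma\Delta}$ on $L^1$ and $t\nabla e^{(\nu t+t^2)\Delta}$ on $L^2$ are uniformly bounded and tend to $0$ on smooth functions. They therefore tend to $0$ strongly, which handles the other two terms.
\end{proof}

\subsection{The main iterative proposition}

In this subsection all fields are defined on $\T^3\times[0,T]$ for some finite $T$. The stress will be a sum of atoms, and the velocity perturbation a sum of blobs.

\begin{defn}
An \emph{atom of level $q$} is a $C^N$ stress $A$, together with a ball $B(x_A,\ell)$ and an interval $J_A\subset[0,T]$ of length $\tau=\ell/V_q$, such that $\delta_q^{1+3\eps}\le\ell\le1/100$, the field $A$ vanishes outside $B(x_A,\ell)\times J_A$, and
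\[
|\del_t^j\nabla^kA|\le\delta_q\ell^{-3-k}\tau^{-j}\qquad(j+k\le N).
\]
\end{defn}

\begin{defn}\label{d:blob}
A \emph{blob of level $q$} is a smooth divergence-free field $b$, together with a radius $\rho_b\ge r_q$, an interval $J_b\subset[0,T]$ of length at least $d_q/V_q$, and an $MV_q$-Lipschitz curve $X_b:J_b\to\T^3$. We require that $b$ vanishes outside $J_b$ and at its endpoints, and that for $t\in J_b$,
\begin{equation}\label{e:blob}
|\del_t^j\nabla^kb|\le MI_q\theta_q^{-j}\big(\rho_b+|x-X_b(t)|\big)^{-3-k}\qquad(j+k\le N+1).
\end{equation}
A family of blobs is \emph{separated} if any two distinct members $b,b'$, of levels $q\ge q'$, satisfy
\begin{equation}\label{e:sep}
\rho_b+\rho_{b'}+|X_b(t)-X_{b'}(t)|\ge d_q\qquad(t\in J_b\cap J_{b'}).
\end{equation}
\end{defn}

The constant $M=M(\eps)$ is fixed in Section \ref{ss:corr}. An atom or blob is \emph{active} at the times in its interval. By \eqref{e:blob} and \eqref{e:id}, a blob of level $q$ satisfies
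\begin{equation}\label{e:norm}
\|b(t)\|_{W^{1,p}}\lesssim I_qr_q^{3/p-4}=\delta_q^{1/2}r_q^{3/p-5/2}\qquad(1\le p\le2).
\end{equation}

All atoms will come from the next lemma. A \emph{packet of type $(m,\rho,\theta)$} on an interval $J\subset[0,T]$ with $|J|\ge\theta$ is a $C^N$ stress $F$ with two properties. First, there is a $(\rho/\theta)$-Lipschitz curve $X$ on $J$ such that $F$ vanishes unless $t\in J$ and $|x-X(t)|\le\rho$. Second, $|\del_t^j\nabla^kF|\le m\rho^{-3-k}\theta^{-j}$ for $j+k\le N$.

\begin{lem}\label{l:cut}
There is $K=K(N)$ with the following property. Suppose that
\begin{equation}\label{e:cut}
\rho\le1/200,\qquad(Km)^{1+3\eps}\le\rho,\qquad2\rho(Km)^{1+6\eps}\le\theta .
\end{equation}
Then a packet of type $(m,\rho,\theta)$ on $J$ is a finite sum of atoms of level $q$, where $Km/2<\delta_q\le Km$. Their intervals lie in $J$, and at most four are active at any time.
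\end{lem}

\begin{proof}
Put $\ell=2\rho$ and $\tau=\ell/V_q$. By \eqref{e:cut}, $\delta_q^{1+3\eps}\le\ell\le1/100$ and $\tau\le\theta$. Cover $J$ by subintervals of length $\tau$ with overlap at most four. Multiply $F$ by a subordinate partition of unity on $J$ whose $j$th derivatives are $O(\tau^{-j})$. On each subinterval $X$ moves by at most $\rho$, so each piece is supported in a ball of radius $\ell$. Its derivatives are at most $C_Nm\ell^{-3-k}\tau^{-j}$. Take $K=2C_N$.
\end{proof}

Fix $\nu\in[0,1]$ and a smooth divergence-free field $u_*$ with $\|u_*\|_{C^N_{x,t}}\le1$. A \emph{flow of stage $q$} is a Reynolds flow of the form
\[
u_q=u_*+\sum_{b\in\mathcal B_q}b,\qquad R_q=\sum_{A\in\mathcal A_q}A,
\]
where $\mathcal B_q$ is a finite separated family of blobs of levels less than $q$, and $\mathcal A_q$ is a finite family of atoms of levels at least $q$.

\begin{prop}\label{p:main}
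There are constants $q_*$, $C_*$ and $\beta_k\ge0$ $(k\ge1)$, depending only on $\eps$, with
\begin{equation}\label{e:beta}
\sum_{k\ge1}\beta_k2^{-sk}\le\frac12,
\end{equation}
such that the following holds. Let $q\ge q_*$ and $1\le Z\le\delta_q^{-s}$. Consider a flow of stage $q$ in which, at every time, the active blobs and the active atoms of level $q$ number at most $Z$ in total. Then one obtains a flow of stage $q+1$ by deleting the atoms of level $q$ and adding:
\begin{enumerate}
\item for each deleted atom $A$, blobs of level $q$ with intervals in $J_A$, at most three of which are active at any time;
\item for each deleted atom $A$, atoms of levels greater than $q$ with intervals in $J_A$, such that at most $\beta_k$ of level $q+k$ are active at any time;
\item further atoms of levels at least $(1+\gamma/2)q$, at most $C_*qZ$ of which are active at any time.
\end{enumerate}
\end{prop}

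We call the atoms in item 2 the \emph{children} of $A$.

\subsection{Proof of Theorems \ref{t:main} and \ref{t:quant} using Proposition \ref{p:main}}

We first show that any smooth stress can be removed without changing the velocity at the endpoints.

\begin{cor}\label{c:remove}
Let $\nu\ge0$, and let $(u,R)$ be a smooth Reynolds flow on a compact interval $J$. Let $\kappa>\sup_J\|R(t)\|_{L^1}$ and $\eta'>0$. There is $w\in C(J;W^{1,\bar p})$, vanishing at both endpoints of $J$, such that $u+w$ is a weak solution and
\[
\sup_J\|w(t)\|_{W^{1,6/5}}\lesssim\kappa^{1/2},\qquad\sup_J\|w(t)\|_{W^{1,1}}\le\eta' .
\]
The implicit constant depends only on $\eps$.
\end{cor}

\begin{proof}
We may take $J=[0,T]$.

\emph{Step 1: treating one ball at a time.} Divide $J$ into $\mathsf n$ equal intervals $J_n$, and let $R_n$ be the time average of $R$ over $J_n$. Let $\psi_i$ be a partition of unity subordinate to boundedly overlapping balls $B(x_i,\lambda)$, with $|\nabla^k\psi_i|\lesssim\lambda^{-k}$. Put $m_{n,i}=\lambda^3(|R_n(x_i)|+\kappa)$. We can fix $\lambda\le1/200$ so small, independently of $\mathsf n$, that
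\[
|\nabla^k(\psi_iR_n)|\lesssim m_{n,i}\lambda^{-3-k}\quad(k\le N),\qquad m_n:=\sum_im_{n,i}\lesssim\kappa .
\]
Choose disjoint intervals $J_{n,i}$ of length $|J_n|m_{n,i}/(2m_n)$ in the interior of $J_n$, and set
\[
\tilde R=\sum_{n,i}|J_n|\zeta_{J_{n,i}}\psi_iR_n,\qquad z(t)=\PP\div\int_0^t(R-\tilde R)\dd t'.
\]
Then $z$ vanishes at the endpoints of every $J_n$, and $\sup_t\|z(t)\|_{C^k}=O(1/\mathsf n)$ for each $k$. The pair
\[
u'=u+z,\qquad R'=\tilde R+\big(\nu Dz-u\otimes z-z\otimes u-z\otimes z\big)
\]
is a smooth Reynolds flow. Fix $\mathsf n$ so large that the bracket has $C^N_x$ norm at most $\kappa$, and so that $\|z(t)\|_{W^{1,6/5}}\le\kappa^{1/2}$ and $\|z(t)\|_{W^{1,1}}\le\eta'/2$.

There is $C=C(N)$ such that, for sufficiently small $\theta$, each term of $\tilde R$ is a packet of type $(C\kappa,\lambda,\theta)$ on $J_{n,i}$. For the same $C$ and $\theta$, a fixed partition of unity splits the bracket into an absolute number of packets of type $(C\kappa,1/200,\theta)$ on $J$.

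\emph{Step 2: rescaling.} For $U>0$, the pair $\big(Uu'(x,Ut),U^2R'(x,Ut)\big)$ is a Reynolds flow on $[0,T/U]$ with viscosity $U\nu$. Call its velocity $u_*$. A packet of type $(C\kappa,\rho,\theta)$ becomes one of type $(CU^2\kappa,\rho,\theta/U)$. For small $U$ we have $U\nu\le1$ and $\|u_*\|_{C^N}\le1$, and \eqref{e:cut} holds. By Lemma \ref{l:cut} we obtain a flow of stage $q_0$ without blobs, in which all atoms have level $q_0$. Here $\delta_{q_0}\lesssim U^2\kappa$, so $q_0\to\infty$ as $U\to0$. At most $n_*$ atoms are active at any time, where $n_*\ge1$ is an absolute constant.

\emph{Step 3: iteration.} Let $n_q$ be the largest number of simultaneously active atoms of level $q$ at stage $q$. We claim that, if $q_0$ is large, Proposition \ref{p:main} applies at every stage $q\ge q_0$ and
\begin{equation}\label{e:count}
n_q\le n_*2^{s(q-q_0)}.
\end{equation}
Suppose that stage $q$ has been reached and \eqref{e:count} holds up to $q$. We may use
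\[
Z_q=3n_*\sum_{i=q_0}^q2^{s(i-q_0)}\lesssim2^{s(q-q_0)},
\]
which is at most $\delta_q^{-s}$ for large $q_0$. Put $q'=q+1$. Every atom of level $q'$ was added through item 2 or item 3 at an earlier stage. Hence
\[
n_{q'}\le\sum_{k=1}^{q'-q_0}\beta_kn_{q'-k}+\sum_{q_0\le i\le q'/(1+\gamma/2)}C_*iZ_i\le2^{s(q'-q_0)}\Big(\frac{n_*}2+C(\eps)q'2^{-s\gamma q'/3}\Big).
\]
This proves the claim for large $q_0$.

At most $3n_q$ blobs of level $q$ are active at once. By \eqref{e:norm}, \eqref{e:eps}, \eqref{e:count} and $s<\eps$, the fields $u_q-u_*$ converge in $C_tW^{1,\bar p}\subset C_tL^2$. The limit $w_*$ vanishes at both endpoints and satisfies
\[
\|w_*(t)\|_{W^{1,6/5}}\lesssim\sum_{q\ge q_0}n_q\delta_q^{1/2}\lesssim\delta_{q_0}^{1/2},\qquad\|w_*(t)\|_{W^{1,1}}\lesssim\sum_{q\ge q_0}n_q\delta_q\lesssim\delta_{q_0}.
\]
An atom of level $i$ is kept until stage $i$, so $\sup_t\|R_q(t)\|_{L^1}\lesssim\sum_{i\ge q}n_i\delta_i\to0$. Thus $u_*+w_*$ is a weak solution. The field $w=z+U^{-1}w_*(x,t/U)$ has the stated properties when $U$ is small.
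\end{proof}

\begin{proof}[Proof of Theorem \ref{t:quant}]
Use the flow $(\bar u,\bar R)$ of Lemma \ref{l:data} on $(0,t_*]$, where $t_*<T$ is so small that $\|\curl u^{\mathrm c}\|_{L^1}\le\eta/2$ there. Let $\bar u$ interpolate linearly from $\bar u(t_*)$ to $\ufin$ on $[t_*,T]$, and put $\bar u=\ufin$ afterwards. On these two pieces define $\bar R$ by \eqref{e:anypath}.

Apply Corollary \ref{c:remove} on each of the intervals
\[
[2^{-n-1}t_*,2^{-n}t_*],\qquad[t_*,T],\qquad[T+n,T+n+1]\qquad(n\ge0).
\]
Choose $\eta'$ so that $\|\curl w\|_{L^1}\le\eta/2$. On the first family of intervals, Lemma \ref{l:data} lets us take $\kappa\to0$ as $n\to\infty$. The perturbations join into $w\in C((0,\infty);W^{1,\bar p})$, and $w(t)\to0$ in $W^{1,6/5}\subset L^2$ as $t\to0$.

Thus $u=\bar u+w$ is a weak solution with $u(0)=\uin$ and $u(T)=\ufin$. Moreover $u-u^{\mathrm{lin}}\to0$ in $W^{1,6/5}$ as $t\to0$. The heat semigroup is strongly continuous on $L^p$ and does not increase total variation. This gives both assertions about $\omega$. If $\uin$ is smooth, we instead interpolate linearly from $\uin$ to $\ufin$ on the single interval $[0,T]$.
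\end{proof}

Theorem \ref{t:main} follows by applying Theorem \ref{t:quant} with $\eta/2$ in place of $\eta$, for infinitely many choices of $\ufin$ with $\|\curl\ufin\|_{L^1}\le\eta/2$.

\subsection{Proof sketch for Proposition \ref{p:main}}

A vortex ring of energy $\delta$ and speed $V$ has $W^{1,3/2}$ norm of order $(\delta V)^{1/3}$. So $\delta V$ must be almost non-increasing from an atom to its children. We proceed as follows.
\begin{enumerate}
\item We smooth the atom and average it in time.
\item We approximate the average by a piecewise affine stress on a grid of relative size $H$. The remainder is cut into small \emph{tiles}. Modulo a pressure, the affine part is a sum of \emph{beams} of relative width $h\ll H$.
\item Each tile and beam receives its own time slot. The tiles give children directly.
\item Each beam is replaced by two rings, which take up momentum at one end and release it at the other. This creates children at the ends. For fixed $H$ there are only $O(h^{-2})$ beams. As a result $\delta$ is multiplied by about $h$ and $V$ by about $h^{-1}$.
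\item The two rings are displaced by $\pm\xi$. The symmetry cancels the torque, and $\xi$ is chosen to avoid all other rings.
\item The remaining errors gain a power of $\delta_q$, and need few atoms.
\end{enumerate}

\section{The iterative step}\label{s:step}

We drop the index $q$ from $\delta,r,d,V,I,\theta$. Fix an atom $A$ of level $q$, with ball $B(x_A,\ell)$ and interval $J_A=[t_A,t_A+\tau]$. Then
\begin{equation}\label{e:scales}
I=\delta\tau/\ell,\qquad r\le d\le\delta^s\ell .
\end{equation}
We choose small numbers $\mu$, $H$ and $h$, in this order and depending only on $\eps$. After that we take $q_*$ large. In this section $C$ and $c$ denote positive constants which may depend on $\eps$ and $\mu$, but \emph{not on $H$ or $h$}. Constants $C_N$ depend only on $N$.

A packet of type $(\hat m\delta,\hat\rho\ell,\hat\theta\tau)$ is said to have \emph{relative type} $(\hat m,\hat\rho,\hat\theta)$. Since $\delta^{1+3\eps}\le\ell$ and $\tau=\ell\delta^{1+6\eps}$, it satisfies \eqref{e:cut} provided that
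\begin{equation}\label{e:rel}
\hat\rho\le1/2,\qquad(K\hat m)^{1+3\eps}\le\hat\rho,\qquad2\hat\rho(K\hat m)^{1+6\eps}\le\hat\theta .
\end{equation}
It then gives atoms of level $q+k$, where $K\hat m/2<2^{-k}\le K\hat m$.

\subsection{Smoothing}\label{ss:smooth}

Let $S(y,\sigma)=\delta^{-1}\ell^3A(x_A+\ell y,t_A+\tau\sigma)$. We regard $S$ as a field on $\Omega=\R^3\times\Sigma$, where $\Sigma\supset[0,1]$ is the rescaled interval $[0,T]$. Its derivatives up to order $N$ are bounded by $1$, and it vanishes outside $\Omega_0=B(0,1)\times[0,1]$.

Take a standard partition of unity $\psi_i$ on $\Omega$ at scale $\mu$, with supports of diameter at most $\mu$. In the support of each $\psi_i$ choose a point, lying outside $\Omega_0$ whenever possible. Let $S_i$ be the Taylor polynomial of $S$ of degree $N-1$ at that point, and set $S^\flat=\sum_i\psi_iS_i$. If the point lies outside $\Omega_0$, then $S_i=0$. Hence $S^\flat$ is smooth and vanishes outside $\Omega_0$, and each of its derivatives is bounded by a constant $C$. Let $A^\flat$ be the corresponding field in the original variables.

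The derivatives of order $k\le N$ of $\psi_i(S-S_i)$ are bounded by $C_N\mu^{N-k}$. So $A-A^\flat$ is a sum of packets of relative type $(C_N\mu^{N+3},\mu,\mu)$ on subintervals of $J_A$. Each time lies in at most $C_N\mu^{-3}$ of these intervals. For small $\mu$, condition \eqref{e:rel} holds. We obtain children of a single level $q+k_1$, with $k_1$ depending only on $\mu$ and $N$, and at most $C_N\mu^{-3}$ of them are active at once. Since $s(N+3)>3$, we can fix $\mu$ so that
\begin{equation}\label{e:mu}
C_N\mu^{-3}2^{-sk_1}\le1/4 .
\end{equation}

\subsection{Tiles and beams}

Put $\bar S=\int_0^1S^\flat\dd\sigma$. Write $\lambda_i=2^{-i}H$, and take $h=\lambda_{i_*}$ for a large integer $i_*$.

\begin{lem}\label{l:beams}
For small $H$ there is a finite decomposition
\[
\bar S=\pi_0\,\Id+\sum\mathsf T+\sum\mathsf B
\]
into smooth stresses supported in $B(0,2)$, with the following properties.
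\begin{enumerate}
\item Each \emph{tile} $\mathsf T$ has an order $i\in\{0,\dots,i_*\}$. It is supported in a ball of radius $\lambda_i$, and $|\nabla^k\mathsf T|\le CH^2\lambda_i^{-k}$. There are at most $CH^{-1}\lambda_i^{-2}$ tiles of order $i$.
\item There are at most $CH^{-1}h^{-2}$ \emph{beams} $\mathsf B$. Each satisfies
\[
\div\mathsf B=\big[\Phi(y-y_0)-\Phi(y-y_0-He)\big]e
\]
for some point $y_0$, unit vector $e$ and function $\Phi\ge0$ supported in $B(0,h)$. The field $\Phi e$ has zero torque, and
\[
|\nabla^k\Phi|\le Ch^{-1-k},\qquad\iota_0\le\iota:=\int\Phi\le Ch^2,
\]
where $\iota_0>0$ depends only on $H$ and $h$.
\end{enumerate}
\end{lem}

\begin{proof}
The symmetric matrices have a basis of six matrices of the form $e\otimes e$. It therefore suffices to decompose $f\,e_3\otimes e_3$ in some orthonormal coordinates, where $f$ is supported in $B(0,1)$ and $|\nabla^kf|\le C$.

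Let $\varphi\ge0$ be a mollifier supported in $(-1/4,1/4)$, let $\varphi_\lambda=\lambda^{-1}\varphi(\cdot/\lambda)$, and put $\chi^i=\mathbf 1_{[0,H]}*\varphi_{\lambda_i}$. For a cube $Q=z+[0,H]^3$ with $z\in H\mathbb Z^3$, put $\chi_Q^i(y)=\prod_{n=1}^3\chi^i(y_n-z_n)$. For each $i$ these functions sum to $1$. Keep only the $O(H^{-3})$ cubes within distance $H$ of $B(0,1)$. Let $f_Q$ be the affine Taylor polynomial of $f$ at the centre of $Q$. With $\chi_Q^{-1}:=0$, we have
\[
f=\sum_Q\sum_{i=0}^{i_*}(\chi_Q^i-\chi_Q^{i-1})(f-f_Q)+\sum_Q\chi_Q^{i_*}f_Q .
\]

Near $Q$ we have $|\nabla^k(f-f_Q)|\le CH^{2-k}$. For $i\ge1$, the difference $\chi_Q^i-\chi_Q^{i-1}$ is supported within distance $\lambda_i$ of $\del Q$. A partition of unity at scale $\lambda_i$ therefore splits the $(Q,i)$ term into $O(4^i)$ pieces, and this is also true for $i=0$. Multiplied by $e_3\otimes e_3$, these pieces are the tiles. Their number is as claimed because $H^{-3}4^i=H^{-1}\lambda_i^{-2}$.

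For the last sum write $f_Q=f'(y_1,y_2)+f''y_3$, with $f''$ constant. For any constant $C_0$,
\begin{align*}
f_Q\,e_3\otimes e_3={}&(f''y_3-C_0)\Id+(C_0-f''y_3)(e_1\otimes e_1+e_2\otimes e_2)\\
&+(C_0+f')\,e_3\otimes e_3 .
\end{align*}
After multiplication by $\chi_Q^{i_*}$, the first term goes into $\pi_0\Id$. In the other terms, the coefficient of $e_n\otimes e_n$ does not depend on $y_n$. Choose $C_0$ so that these coefficients lie in $[1,C]$ on $B(0,2)$. Multiply each of the three terms by $\chi_Q^{i_*}$. Then split it with a fixed non-negative partition of unity at scale $h$ in the transverse variable $y^\perp\in e_n^\perp$, and discard zero pieces. We obtain $O(H^2h^{-2})$ beams per cube, each of the form
\[
\mathsf B=\chi^{i_*}(y_n-z_n)\,\phi(y^\perp)\,e_n\otimes e_n .
\]
Here $\phi\ge0$ is supported in a disc of radius $h/4$, and $|\nabla^k\phi|\le Ch^{-k}$. The function $\phi$ dominates one of finitely many non-zero products of cutoffs, and these do not depend on $f$. So $\int\phi\ge\iota_0(H,h)$.

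Let $y_0^\perp$ be the centroid of $\phi$. Put $y_0=y_0^\perp+z_ne_n$ and $\Phi(y)=\varphi_h(y_n)\phi(y^\perp+y_0^\perp)$. The formula for $\div\mathsf B$ follows from $(\chi^{i_*})'=\varphi_h-\varphi_h(\cdot-H)$. The torque vanishes by the choice of $y_0^\perp$.
\end{proof}

\subsection{Time slots}\label{ss:slots}

Assign pairwise disjoint intervals in the interior of $J_A$, called \emph{slots}, to the tiles and beams. A tile of order $i$ receives length $c(i+1)^{-2}H\lambda_i^2\tau$. A beam receives length
\[
\tau'=cHh^2\tau .
\]
The counts in Lemma \ref{l:beams} show that this is possible for a small constant $c$.

For a tile $\mathsf T$ of order $i$ with slot $J'$, set
\[
F_{\mathsf T}(x,t)=\delta\ell^{-3}\tau\,\zeta_{J'}(t)\,\mathsf T\big((x-x_A)/\ell\big).
\]
This is a packet on $J'$ of relative type
\[
\big(C(i+1)^2H\lambda_i,\ \lambda_i,\ c(i+1)^{-2}H\lambda_i^2\big).
\]
The last two conditions in \eqref{e:rel} follow from
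\[
C(i+1)^3H\lambda_i^{3\eps}\le1\qquad\text{and}\qquad C(i+1)^5(H\lambda_i)^{6\eps}\le1 .
\]
Both hold for all $i\ge0$ when $H$ is small. Let $k_0\ge1$ satisfy $12\sum_{k\ge k_0}2^{-sk}\le1/4$. Since $(i+1)^2H\lambda_i\le CH^2$, we can fix $H$ so that, in addition, the children obtained from the $F_{\mathsf T}$ have level at least $q+k_0$.

\subsection{Vortex rings}\label{ss:rings}

Fix a beam, with slot $J'=[t',t'+\tau']$. Its ends and end profiles are
\[
x^0=x_A+\ell y_0,\qquad x^1=x^0+H\ell e,\qquad\Phi^i(x)=\ell^{-3}\Phi\big((x-x^i)/\ell\big)\quad(i=0,1).
\]
Let $\chi$ be a fixed cutoff rescaled to $J'$, with values in $[0,1]$, supported in the interior of $J'$ and equal to $1$ near its middle third $J''$. Define
\[
f_{\mathsf B}=I\dot\chi\,\Phi^0e\ \text{ on the first third of }J',\qquad f_{\mathsf B}=I\dot\chi\,\Phi^1e\ \text{ on the last third},
\]
and $f_{\mathsf B}=0$ at other times. By \eqref{e:scales},
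\begin{equation}\label{e:avg}
\int f_{\mathsf B}\dd t=I(\Phi^0-\Phi^1)e=\delta\ell^{-3}\tau\div_x\big[\mathsf B((x-x_A)/\ell)\big].
\end{equation}

Let $g_\rho$ be the profile of a ring of unit impulse, radius $\rho$ and direction $e$, and let $c_0>0$ be its speed constant. Both are defined in Appendix \ref{s:ring}. Put $\rho_n=2^{-n}h\ell$. For large $q_*$, \eqref{e:scales} gives an integer $\bar n\ge0$ with $r\le\rho_{\bar n}<2r$. We define the impulse, radius and path on $J'$ by
\[
a=\tfrac12I\iota\chi,\qquad\rho^{-3}=\rho_{\bar n}^{-3}(1+\Lambda\tau'\zeta_{J''}),\qquad\dot X=c_0a\rho^{-3}e,\quad X(t')=x^0 .
\]

If $\Lambda=0$, then $|\dot X|\le CVh^2$. The distance travelled is then at most $CHh^4\ell$, which is less than $h\ell$ for small $h$. The distance is an affine function of $\Lambda$ with slope at least $c\iota_0V\tau'$. So there is $0\le\Lambda\lesssim1$ for which $X(t'+\tau')=x^1$, and we fix this value. On $J'$ we then have
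\begin{equation}\label{e:path}
r\lesssim\rho<2r,\qquad|\del_t^ja|\lesssim I\tau^{-j},\qquad|\del_t^j\rho|\lesssim r\tau^{-j},\qquad|\del_t^j\dot X|\lesssim V\tau^{-j}.
\end{equation}
On the first third ($i=0$) and the last third ($i=1$) we have the better bounds
\begin{equation}\label{e:outer}
\rho=\rho_{\bar n},\quad|X-x^i|\le h\ell,\quad|\del_t^j\dot X|\le CVh^2(\tau')^{-j},\quad|\del_t^j\dot a|\le\frac{C\delta}{H\ell}(\tau')^{-j}.
\end{equation}

For an offset $\xi\in B(0,h\ell)$, to be chosen later, the two rings are
\[
w^\pm(x,t)=a(t)\,(\PP g_{\rho(t)})(x-X^\pm(t)),\qquad X^\pm=X\pm\xi .
\]
The transport term in $\del_tw^\pm$ cancels against the first term on the right of \eqref{e:ringeq}. Therefore
\begin{equation}\label{e:wpm}
\del_tw^\pm+\PP\div(w^\pm\otimes w^\pm)=\PP\big[\dot a\,g_\rho(\cdot-X^\pm)\big]+\PP\div E^\pm,
\end{equation}
where
\begin{equation}\label{e:Epm}
E^\pm=\big(a\dot\rho\,\mathcal S_\rho\del_\rho g_\rho+a^2\mathcal Rf_\rho\big)(\cdot-X^\pm).
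\end{equation}
Here we used that $\del_\rho g_\rho$ has zero mean and torque, and that $f_\rho$ has zero mean.

Next we compare the force in \eqref{e:wpm} with $f_{\mathsf B}$. Both vanish near $J''$. On the outer thirds,
\begin{align*}
f_{\mathsf B}-\sum_\pm\dot a\,g_{\rho_{\bar n}}(\cdot-X^\pm)={}&I\dot\chi\Big[\Phi^ie-\frac\iota2\sum_\pm g_{\rho_0}(\cdot-X^\pm)\Big]\\
&+\sum_{n=0}^{\bar n-1}\sum_\pm\dot a\,(g_{\rho_n}-g_{\rho_{n+1}})(\cdot-X^\pm).
\end{align*}
The square bracket is supported in $B(x^i,3h\ell)$ and has zero mean. Its torque about $x^i$ is $-\iota(X-x^i)\times e=0$, because the offsets cancel. Its $k$th spatial derivatives are bounded by $Ch^2\rho_0^{-3-k}$. Each $g_{\rho_n}-g_{\rho_{n+1}}$ also has zero mean and torque.

Apply $\mathcal S_{3h\ell}$, centred at $x^i$, to the bracket, and apply $\mathcal S_{\rho_n}$ to $g_{\rho_n}-g_{\rho_{n+1}}$. We obtain
\begin{equation}\label{e:FB}
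f_{\mathsf B}-\sum_\pm\dot a\,g_\rho(\cdot-X^\pm)=\div F_{\mathsf B}.
\end{equation}
Give the term coming from the bracket the index $n=0$. Since $Ih^2/\tau'\le C\delta/(H\ell)$, a term of $F_{\mathsf B}$ with index $n$ has $k$th derivatives bounded by $C\delta(H\ell)^{-1}\rho_n^{-2-k}$. By \eqref{e:outer}, each time derivative costs at most $C2^n/\tau'$, and $|\dot X|\le h\ell/\tau'$ for small $h$. So on each outer third, $F_{\mathsf B}$ is a sum of packets of relative type
\[
\big(C2^{-n}h/H,\ 6\cdot2^{-n}h,\ c2^{-n}Hh^2\big),
\]
with at most three for each $n$.

These packets satisfy \eqref{e:rel} for all $n$ as soon as $Ch^{3\eps}\le H^{1+3\eps}$ and $Ch^{6\eps}\le H^{2+6\eps}$. Fix $h$ so small that this holds, and so that the resulting children have level at least $q+k_0$. Different values of $n$ give different levels.

The slots are disjoint. Hence at most twelve children of any one level, coming from tiles or beams, are active at once. Item 2 of Proposition \ref{p:main} therefore holds with
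\[
\beta_k=12\cdot\mathbf 1_{k\ge k_0}+C_N\mu^{-3}\mathbf 1_{k=k_1}.
\]
The bound \eqref{e:beta} follows from \eqref{e:mu} and the choice of $k_0$.

\subsection{The time corrector and the offsets}\label{ss:corr}

Define
\[
z_A(t)=\PP\int_0^t\Big(\div A^\flat-\sum_{\mathsf T}\div F_{\mathsf T}-\sum_{\mathsf B}f_{\mathsf B}\Big)\dd t'' .
\]
By Lemma \ref{l:beams} and \eqref{e:avg}, the integral over all of $J_A$ is a gradient. So $z_A$ is smooth and vanishes outside $J_A$ and at its endpoints. The integrand is supported in $B(x_A,2\ell)$, and its derivatives are $\lesssim\delta\ell^{-4-k}\tau^{-j}$. Lemma \ref{l:kernel} and \eqref{e:path} give
\[
|\del_t^j\nabla^kz_A|\lesssim I\tau^{-j}(\ell+|x-x_A|)^{-3-k},\qquad|\del_t^j\nabla^kw^\pm|\lesssim I\theta^{-j}(r+|x-X^\pm|)^{-3-k}.
\]
The constants here and in \eqref{e:path} depend only on $\eps,\mu,H,h$. Choose $M$ in Definition \ref{d:blob} larger than all of them.

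For large $q_*$ we have $\tau\ge\tau'\ge d/V\ge\theta$. Thus $z_A$ is a blob of level $q$ with radius $\ell$, interval $J_A$ and constant centre $x_A$. Each $w^\pm$ is a blob of level $q$ with radius $r$, interval $J'$ and centre $X^\pm$. This gives item 1 of Proposition \ref{p:main}.

\begin{lem}\label{l:avoid}
If $q_*$ is large, the offsets can be chosen so that the old and new blobs together form a separated family.
\end{lem}

\begin{proof}
A pair containing a new corrector satisfies \eqref{e:sep}, since $\ell\ge d$. We choose the offsets for the finitely many new beams one after another. Note that the path $X$ does not depend on $\xi$.

Cover the slot of the current beam by $\lesssim\ell/d$ intervals of length $d/V$. Consider the blobs already placed. Each has an interval of length at least $d/V$ and speed at most $MV$. If such a blob is active during one of the covering intervals, it is active at one of the two endpoints. So there are at most $6Z$ such blobs for each covering interval. For each of them, $X_b-X$ varies by $\lesssim d$ during that interval.

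It follows that the set of $\xi$ with $|\xi|<d$, or with $|X(t)\pm\xi-X_b(t)|<d$ for some admissible $b$ and $t$, has measure
\[
\lesssim Z(\ell/d)d^3\le\delta^{-s}\ell d^2\le\delta^s\ell^3 .
\]
For large $q_*$, this set does not cover $B(0,h\ell)$.
\end{proof}

\subsection{The new stress}

The children of $A$ sum to $A-A^\flat+\sum F_{\mathsf T}+\sum F_{\mathsf B}$. Let $R^{\mathrm{del}}$ be the sum of all atoms of level $q$, and let $R^{\mathrm{ch}}$ be the sum of their children. Let $w$ be the sum of all new blobs. From \eqref{e:wpm}, \eqref{e:FB} and the definition of $z_A$,
\[
\del_tw+\PP\div\sum w^\pm\otimes w^\pm=\PP\div\Big(R^{\mathrm{del}}-R^{\mathrm{ch}}+\sum E^\pm\Big),
\]
where the sums run over all new rings. Hence \eqref{e:rey} holds for
\[
u_{q+1}=u_q+w,\qquad R_{q+1}=R_q-R^{\mathrm{del}}+R^{\mathrm{ch}}-E,
\]
with the smooth stress
\begin{equation}\label{e:E}
E=\Big(w\otimes w-\sum w^\pm\otimes w^\pm\Big)+u_q\otimes w+w\otimes u_q-\nu Dw+\sum E^\pm .
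\end{equation}
It remains to write $-E$ as a sum of atoms as in item 3 of Proposition \ref{p:main}.

\section{Estimates of the stress error}\label{s:est}

At most $3Z$ blobs, old or new, are active at any time. When none is active, $E$ vanishes. At all other times put
\[
L(x,t)=r+\min\{|x-X_b(t)|:b\text{ is active at time }t\},
\]
so that $r\le L\le7$.

\begin{prop}\label{p:E}
For $j+k\le N$,
\begin{equation}\label{e:Ebound}
|\del_t^j\nabla^kE|\lesssim\delta^{-2s}\cdot\delta\,\theta^{-j}L^{-3-k}\frac r{\max(L,d)} .
\end{equation}
\end{prop}

\begin{proof}
Expand \eqref{e:E} in blobs. At each time there are $\lesssim Z^2\le\delta^{-2s}$ terms. We bound each one by the right-hand side of \eqref{e:Ebound} without the factor $\delta^{-2s}$.

\emph{Products of blobs.} Let $b$ have level $q$ and $b'$ have level $q'\le q$. The squares of the new rings have been subtracted. So either $b\ne b'$, or $b=b'$ is a corrector. Put
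\[
L_b=\rho_b+|x-X_b|,\qquad L_{b'}=\rho_{b'}+|x-X_{b'}|,\qquad L_*=\max(L_b,L_{b'}).
\]
Both $L_b$ and $L_{b'}$ are at least $L$. Also $L_*\ge d/2$, by \eqref{e:sep} in the first case and by $\ell\ge d$ in the second. By \eqref{e:id}, $I_{q'}=r_{q'}^{3-\alpha}\le L_*^{3-\alpha}$. Since $\theta_{q'}\ge\theta$, we obtain
\[
|\del_t^j\nabla^k(b\otimes b')|\lesssim\theta^{-j}L^{-3-k}\,I\,I_{q'}L_*^{-3}\le\delta\,\theta^{-j}L^{-3-k}(r/L_*)^\alpha .
\]
This suffices, because $\alpha>1$ and $L_*\ge\max(L,d/2)\ge r$.

\emph{Products with $u_*$.} These are $\lesssim I\theta^{-j}L^{-3-k}$, and $I=\delta r^\alpha\lesssim\delta r/\max(L,d)$.

\emph{The viscous term.} For a new blob, $|\del_t^j\nabla^kDb|\lesssim\delta\,\theta^{-j}L^{-3-k}(VL)^{-1}$. Moreover
\[
\frac1{VL}=\frac rL\,\delta^{2\eps}\le\frac rL\cdot\frac rd\le\frac r{\max(L,d)} .
\]

\emph{The change of radius.} The first term in \eqref{e:Epm} is supported where $L\le5r$. By \eqref{e:path} and Lemma \ref{l:anti}, its derivatives are
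\[
\lesssim I(r/\tau)\,\theta^{-j}r^{-3-k}=\delta(r/\ell)\,\theta^{-j}r^{-3-k}.
\]
This suffices, since $\ell\ge d\ge r$.

\emph{The periodisation error.} By \eqref{e:frho} and Lemma \ref{l:kernel}, the second term in \eqref{e:Epm} has derivatives $\lesssim I^2r^{-1}\theta^{-j}L^{-2-k}$. Here $I^2r^{-1}=\delta r^2$ and $L\le7$, which gives the required bound.
\end{proof}

\section{Decomposition of the error into atoms}\label{s:cut}

\begin{prop}\label{p:cut}
If $q_*$ is large, then $-E$ is a finite sum of atoms of levels at least $(1+\gamma/2)q$. The number of them active at any time is $\lesssim qZ$.
\end{prop}

\begin{proof}
If there is no atom of level $q$, then $E=0$. Otherwise $T\ge\theta$. Cover $[0,T]$ by subintervals $J$ of length $\theta$ with overlap at most four, and take a subordinate partition of unity at that scale.

Fix an interval $J$ on which $E\not\equiv0$. A blob that is active during $J$ is active at an endpoint of $J$. Choose one position $X_b(t)$, with $t\in J\cap J_b$, for each such blob. This gives a set $Y$ of at most $6Z$ points. During $J$ each centre moves by at most $MV\theta=Mr$. Hence
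\[
L_J(x):=r+\dist(x,Y)\lesssim L(x,t)\qquad(t\in J),
\]
and \eqref{e:Ebound} holds on $J$ with $L_J$ in place of $L$.

The function $L_J$ is $1$-Lipschitz with values in $[r,7]$. So there is a finite Whitney partition of unity $\psi_i$ on $\T^3$, subordinate to boundedly overlapping balls $B(x_i,\lambda_i)$, with $\lambda_i=10^{-4}L_J(x_i)$ and $|\nabla^k\psi_i|\lesssim\lambda_i^{-k}$. The balls with $\lambda_i\in[\lambda,2\lambda]$ lie within distance $O(\lambda)$ of $Y$, so there are $\lesssim Z$ of them. There are $\lesssim\log(1/r)\lesssim q$ dyadic ranges, and hence $\lesssim qZ$ balls in all.

Multiply $-E$ by both partitions of unity. The pieces are packets on $J$ of type $(m_i,\lambda_i,\theta)$, where
\[
m_i=C(\eps)\,\delta^{1-2s}\frac r{\max(\lambda_i,d)}\lesssim\delta^{1+\gamma}.
\]
We check \eqref{e:cut}. Clearly $\lambda_i\le1/200$. Furthermore,
\begin{align*}
\frac{m_i^{1+3\eps}}{\lambda_i}&\lesssim\delta^{(1+\gamma)(1+3\eps)-(1+4\eps)},\\
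\frac{\lambda_im_i^{1+6\eps}}\theta&\lesssim\delta^{-2s(1+6\eps)}\Big(\frac rd\Big)^{6\eps}=\delta^{6\eps(\eps-s)-2s(1+6\eps)} .
\end{align*}
Both exponents are positive by \eqref{e:par}, so Lemma \ref{l:cut} applies when $q_*$ is large. The resulting levels $q'$ satisfy $\delta_{q'}\lesssim\delta^{1+\gamma}$. For large $q_*$ this gives $q'\ge(1+\gamma/2)q$.
\end{proof}

This proves item 3, and completes the proof of Proposition \ref{p:main}.

\appendix

\section{A smooth vortex ring}\label{s:ring}

We use the following case of the existence theorem of Fraenkel and Berger \cite{FB}; see also \cite{AS}. Let $(\varrho,\vartheta,y_3)$ be cylindrical coordinates. Let $f:\R\to[0,\infty)$ be bounded, non-decreasing, H\"older continuous, and positive exactly on $(0,\infty)$. Let $c_0,k>0$. Then for some $\lambda>0$ there is an axisymmetric, swirl-free, divergence-free field $W\in L^2(\R^3)$ with
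\[
\curl W=\lambda\varrho f(\Psi)e_\vartheta,\qquad\Psi=\psi-\tfrac12c_0\varrho^2-k .
\]
Here $\psi$ is the Stokes stream function of $W$, so that $W=\varrho^{-1}(\del_\varrho\psi\,e_3-\del_3\psi\,e_\varrho)$. It is continuous and vanishes on the axis, and the core $\{\Psi>0\}$ is non-empty and bounded.

Take $f(t)=e^{-1/t}$ for $t>0$. Since $k>0$, the core stays away from the axis. Elliptic regularity then shows that $\curl W$ is smooth and compactly supported. Put
\[
G(\varrho,y_3)=\int_\varrho^\infty\lambda\varrho'f(\Psi(\varrho',y_3))\dd\varrho',\qquad g=Ge_3 .
\]
Then $G\in C_c^\infty(\R^3)$ is axisymmetric, non-negative and non-zero, and $\curl g=\curl W$. Hence $W=\PP_{\R^3}g$, and $g$ has zero torque. We have
\[
\curl g\times(W-c_0e_3)=\lambda f(\Psi)\nabla\Psi,\qquad\curl g\times e_3=\del_3g-\nabla G .
\]
Therefore $\curl g\times W=c_0\del_3g+\nabla\pi_1$ for some $\pi_1\in C_c^\infty$. We rescale space and amplitude so that $g$ and $\pi_1$ are supported in $B(0,1)$ and $\int G=1$. This changes $c_0$ to another positive constant.

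For a unit vector $e$, choose a rotation $O$ with $Oe_3=e$. For $\rho\le1/10$ set
\[
g_\rho(y)=\rho^{-3}G(O^{\mathsf T}y/\rho)\,e .
\]
This field has integral $e$ and zero torque. Regarding it also as a field on $\T^3$, define
\[
f_\rho=\curl g_\rho\times(\PP g_\rho-\PP_{\R^3}g_\rho),
\]
which is supported in $B(0,\rho)$. The identity $\div(v\otimes v)=\curl v\times v+\nabla|v|^2/2$, with $v=\PP g_\rho$, gives
\begin{equation}\label{e:ringeq}
\PP\div(\PP g_\rho\otimes\PP g_\rho)=\PP\big[c_0\rho^{-3}(e\cdot\nabla)g_\rho+f_\rho\big].
\end{equation}
Taking the mean shows that $\int f_\rho=0$.

The periodic and Euclidean Green functions differ by a smooth function near the origin. So on $B(0,1/2)$, the field $\PP g_\rho-\PP_{\R^3}g_\rho$ is the convolution of $g_\rho$ with a fixed smooth kernel. It follows that
\begin{equation}\label{e:frho}
|\del_\rho^j\nabla^kf_\rho|\lesssim\rho^{-4-j-k}.
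\end{equation}

\section{Inverse divergence operators}\label{s:div}

For a vector field $f$ on $\T^3$, let $v$ be the mean-free solution of $\Delta v=f-(2\pi)^{-3}\int f$. Put $\mathcal Rf=Dv-(\div v)\Id$. This is a variant of the operator in \cite{DS}. The field $\mathcal Rf$ is a stress, and $\div\mathcal Rf=f$ if $f$ has zero mean.

\begin{lem}\label{l:kernel}
Let $\rho\le1/100$. Let $f$ be supported in $B(x_0,2\rho)$, with $|\nabla^if|\le m\rho^{-3-i}$ for $i\le k+1$. Then
\[
|\nabla^k\PP f|\le C_km(\rho+|x-x_0|)^{-3-k},\qquad|\nabla^k\mathcal Rf|\le C_km(\rho+|x-x_0|)^{-2-k}.
\]
\end{lem}

\begin{proof}
We have $\PP f=f-\nabla\div v$. The derivatives of order $i\ge1$ of the periodic Green function are $O(|x|^{-1-i})$. This gives the bounds for $|x-x_0|\ge4\rho$. For $|x-x_0|\le4\rho$, split the Green function into the Newtonian kernel and a smooth remainder. Apply the Schauder estimate, rescaled to $B(x_0,4\rho)$, to the first part. The second part contributes $O(m)$.
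\end{proof}

We also need a compactly supported inverse divergence. Such operators appear in \cite{IO}; we include a short construction.

\begin{lem}\label{l:anti}
There is a linear map $\mathcal S_\rho$ from smooth vector fields supported in $B(0,\rho)$ to smooth stresses supported in $B(0,2\rho)$, such that
\[
\|\nabla^k\mathcal S_\rho f\|_\infty\le C_k\rho^{1-k}\sum_{i\le k+1}\rho^i\|\nabla^if\|_\infty .
\]
If $f$ has zero mean and zero torque, then $\div\mathcal S_\rho f=f$. The map $\mathcal S_\rho$ is obtained from $\mathcal S_1$ by scaling.
\end{lem}

\begin{proof}
Let $\rho=1$, and fix $\varphi\in C_c^\infty(-1,1)$ with integral $1$. For a scalar $\phi$ supported in $[-1,1]^3$, set $\phi_0=\phi$ and, for $l=1,2,3$,
\[
\phi_l=\varphi(y_l)\int_\R\phi_{l-1}\dd y_l,\qquad\Gamma_l\phi=\int_{-\infty}^{y_l}(\phi_{l-1}-\phi_l)\dd y_l .
\]
Each $\Gamma_l$ is bounded on $C^k$ and preserves support in the cube. If $\int\phi=0$, then $\del_l\Gamma_l\phi=\phi$, with summation over repeated indices.

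Put $F_{ij}=\Gamma_jf_i$, and let $F^{\mathrm s}$ and $F^{\mathrm a}$ be its symmetric and antisymmetric parts. Define
\[
(\mathcal S_1f)_{ij}=F^{\mathrm s}_{ij}+\del_l\big(\Gamma_jF^{\mathrm a}_{il}+\Gamma_iF^{\mathrm a}_{jl}\big).
\]
This is symmetric and has the stated support and bounds. If $\int f=0$, then $\div F=f$ and $\int F_{ij}=-\int y_jf_i$. If the torque also vanishes, then $\int F^{\mathrm a}=0$, and so $\del_j\del_l\Gamma_jF^{\mathrm a}_{il}=\del_lF^{\mathrm a}_{il}$. Finally $\del_j\del_l\Gamma_iF^{\mathrm a}_{jl}=0$ by antisymmetry. Hence $\div\mathcal S_1f=\div F=f$.
\end{proof}

\begin{thebibliography}{HQSZ26}
\small
\bibitem[Adm26]{Adm} \emph{Global existence of admissible weak solutions for the incompressible Euler equations}, preprint, arXiv:2612.15427.
\bibitem[AS89]{AS} A.~Ambrosetti and M.~Struwe, \emph{Existence of steady vortex rings in an ideal fluid}, Arch. Ration. Mech. Anal. 108 (1989), 97--109.
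\bibitem[BCK24]{BCK} E.~Bru\`e, M.~Colombo and A.~Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.
\bibitem[BCV22]{BCV} T.~Buckmaster, M.~Colombo and V.~Vicol, \emph{Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1}, J. Eur. Math. Soc. 24 (2022), 3333--3378.
\bibitem[BV19]{BV} T.~Buckmaster and V.~Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. 189 (2019), 101--144.
\bibitem[CL22]{CL} A.~Cheskidov and X.~Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. 229 (2022), 987--1054.
\bibitem[Del91]{De} J.-M.~Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991), 553--586.
\bibitem[DM87]{DM} R.~DiPerna and A.~Majda, \emph{Concentrations in regularizations for 2-D incompressible flow}, Comm. Pure Appl. Math. 40 (1987), 301--345.
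\bibitem[DS13]{DS} C.~De Lellis and L.~Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. 193 (2013), 377--407.
\bibitem[FB74]{FB} L.~E.~Fraenkel and M.~S.~Berger, \emph{A global theory of steady vortex rings in an ideal fluid}, Acta Math. 132 (1974), 13--51.
\bibitem[FLT00]{FLT} G.~Furioli, P.~G.~Lemari\'e-Rieusset and E.~Terraneo, \emph{Unicit\'e dans $L^3(\R^3)$ et d'autres espaces fonctionnels limites pour Navier--Stokes}, Rev. Mat. Iberoam. 16 (2000), 605--667.
\bibitem[HQSZ26]{HQSZ} T.~Y.~Hou, X.~Qin, P.~Song and W.~Zhang, \emph{A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations}, arXiv:2611.06117.
\bibitem[HWY25]{HWY} T.~Y.~Hou, Y.~Wang and C.~Yang, \emph{Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation}, arXiv:2509.25116.
\bibitem[IO16]{IO} P.~Isett and S.-J.~Oh, \emph{On nonperiodic Euler flows with H\"older regularity}, Arch. Ration. Mech. Anal. 221 (2016), 725--804.
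\bibitem[KMY22]{KMY} C.~Khor, C.~Miao and W.~Ye, \emph{Infinitely many non-conservative solutions for the three-dimensional Euler equations with arbitrary initial data in $C^{1/3-\eps}$}, arXiv preprint, 2022.
\bibitem[Li26]{Li} S.~Li, \emph{Global weak solutions to the two-dimensional Euler equations with initial vorticity of arbitrary sign}, arXiv:2611.39779.
\bibitem[LM01]{LM} P.-L.~Lions and N.~Masmoudi, \emph{Uniqueness of mild solutions of the Navier--Stokes system in $L^N$}, Comm. Partial Differential Equations 26 (2001), 2211--2226.
\bibitem[MS23]{MS} F.~Mengual and L.~Sz\'ekelyhidi Jr., \emph{Dissipative Euler flows for vortex sheet initial data without distinguished sign}, Comm. Pure Appl. Math. 76 (2023), 163--221.
\bibitem[NW26]{NW} Q.-H.~Nguyen and Z.~Wang, \emph{Flexibility for the three-dimensional Navier--Stokes equations via moving Hill vortices}, arXiv:2608.20068.
\bibitem[Sz\'e11]{Sz} L.~Sz\'ekelyhidi Jr., \emph{Weak solutions to the incompressible Euler equations with vortex sheet initial data}, C. R. Math. Acad. Sci. Paris 349 (2011), 1063--1066.
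\bibitem[VS26]{VS} \emph{Existence of vortex sheets without distinguished sign}, preprint, arXiv:2612.48557.
\bibitem[Wie11]{Wi} E.~Wiedemann, \emph{Existence of weak solutions for the incompressible Euler equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 727--730.
\end{thebibliography}

\end{document}
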